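\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\pr}{{\rm pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innertheorem}{Theorem}
\newenvironment{maintheorem}[1]
    {\renewcommand\theinnertheorem{#1}\innertheorem}
    {\endinnertheorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Almost periodic geodesic flows of reversible metrics are periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

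\begin{document}

\begin{abstract}
The geodesic flows of Katok's asymmetric Finsler metrics return arbitrarily close to the identity without being periodic. We show that this never happens for a Riemannian or reversible Finsler metric on a closed manifold. In particular, an equicontinuous geodesic flow is periodic, a result previously known for surfaces. It is enough to assume that, for a sequence of lengths tending to infinity, the distance between the endpoints of a geodesic tends uniformly to zero. The proof compares an integer-valued volume for sets of loops with the equality case of a symmetrization inequality.
\end{abstract}

\maketitle

\begin{flushright}
\begin{small}
{\it The wheel is come full circle; I am here.}\\
--- King Lear (Act V, Scene 3)
\end{small}
\end{flushright}

\section{Introduction}

The purpose of this paper is to determine the closed Riemannian manifolds whose geodesic flow is almost periodic. Throughout, $M$ is a closed connected manifold of dimension $n\geq 2$, and Finsler metrics are smooth and quadratically convex.

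A flow $\phi_t$ on a compact metric space is {\it equicontinuous}, or uniformly almost periodic, if the maps $\phi_t$, $t\in\R$, form an equicontinuous family. Periodic flows have this property. So do the geodesic flows of Katok's asymmetric metrics on spheres~\cite{Katok}, which combine the round geodesic flow with a rotation and are usually not periodic. Pries~\cite{Pries} proved that the geodesic flow of a closed Riemannian surface is equicontinuous only if all geodesics are closed, and left the case of higher dimensions open. We settle it here.

\begin{maintheorem}{I}\label{equicontinuous}
The geodesic flow of a Riemannian or reversible Finsler metric on a closed manifold is equicontinuous if and only if it is periodic.
\end{maintheorem}

Much less than equicontinuity is needed.

\begin{definition}
Let $\delta(t)$ be the maximum of $\dist(\gamma(0),\gamma(t))$ over all unit-speed geodesics $\gamma$. The metric is {\it almost refocusing} if $\liminf_{t\to\infty}\delta(t)=0$.
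\end{definition}

\begin{maintheorem}{II}\label{refocusing}
If a reversible Finsler metric on a closed manifold is almost refocusing, then its geodesic flow is periodic. More precisely, the universal cover is compact and Zoll: its geodesics are closed and have the same prime length.
\end{maintheorem}

In other words, unless the flow is periodic there is a constant $c>0$ such that for every large $t$ some geodesic of length $t$ ends at distance at least $c$ from where it began. The hypothesis involves neither velocities, nor derivatives of the flow, nor a rate of convergence. It is satisfied whenever $\phi_{t_i}$ tends uniformly to the identity for some $t_i\to\infty$. Hence non-periodic flows obtained as sufficiently fast limits of periodic ones, in the manner of the ergodic examples in~\cite{Katok}, cannot be geodesic flows of reversible metrics.

Almost refocusing at a single point was studied by Chernov, Kinlaw, and Sadykov~\cite{CKS}, who showed that it forces the fundamental group to be finite. Another feature of Katok's metrics, having finitely many closed geodesics, has recently been excluded for Riemannian metrics on spheres and projective spaces~\cite{OpenAI,CDZ}. If the flow is periodic from the outset, the second sentence of Theorem~\ref{refocusing} is the statement conjectured by Berger, which for Riemannian spheres is due to Gromoll and Grove~\cite{GG}, Radeschi and Wilking~\cite{RW}, and Dittmer~\cite{Dittmer}. We use none of these results. Our subject is the passage from recurrence to periodicity, where there is at first no circle action and no control on the Morse indices or the degeneracy of closed geodesics.

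A Finsler metric is {\it geodesically reversible} if its geodesics, run backwards, are geodesics up to reparametrization. For these metrics we have the following result.

\begin{maintheorem}{III}\label{Jacobi}
Let $F$ be a geodesically reversible Finsler metric on a closed manifold. If the differentials $d\phi_t$ of its geodesic flow on the unit tangent bundle are uniformly bounded, then the flow is periodic and $F$ is the sum of a reversible metric and an exact $1$-form.
\end{maintheorem}

The plan of the proof resembles that of \'Alvarez Paiva's work on geodesically reversible Zoll metrics~\cite{AP}. There, periodicity makes the volume an integer, symmetrization under reversal gives an inequality, and the equality case gives rigidity. We work with the set $\Lambda^t$ of loops of speed at most $t$. Its volume is the normalized dimension of its cohomology, taken equivariantly for the reversal of loops, and is an integer when $t$ is just past a return time. The Brunn-Minkowski inequality is replaced by an elementary one: in a quotient of a polynomial ring in two variables, the symmetric polynomials fill at least half the dimension. The equality case carries the structure of $\Lambda^t$ over to $\Lambda^{t/2}$, and so transports information from very long geodesics to the shortest ones.

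Several ingredients are borrowed. The reversal of loops is exploited in~\cite{RW}. The comparison of a level with its double by Smith theory follows Seidel~\cite{Seidel}, Shelukhin~\cite{Shelukhin}, and \c{C}ineli, Ginzburg, and G\"urel~\cite{CGG}. Our cohomology classes are equivariant versions of Goresky-Hingston powers~\cite{GH}, and the last step is a Lusternik-Schnirelmann argument as in~\cite{MS,GGM}.

Section~\ref{fronts} extracts the topological content of almost refocusing. Section~\ref{classes} constructs the cohomology classes, Section~\ref{volumes} contains the volume argument, and Section~\ref{proofs} completes the proofs.

\section{Wave fronts that almost refocus}\label{fronts}

In Sections~\ref{fronts} to~\ref{volumes} the manifold $M$ is simply connected and the metric is reversible and almost refocusing. Cohomology is sheaf cohomology with coefficients in $\F=\Z/2$. It agrees with singular cohomology on manifolds and on their spaces of continuous paths and loops.

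Let $\Lambda$ be the space of continuous maps $\R/\Z\to M$, which contains $M$ as the constant loops. Let $\Lambda^t$ be the compact subspace of $t$-Lipschitz loops. The corresponding spaces of loops based at $p$ are $\Omega_p$ and $\Omega_p^t$.

\subsection{The kernel of the geodesic flow}
For $t\geq0$, let $K_t$ be the derived direct image of the constant sheaf under the map that sends a $1$-Lipschitz path $[0,t]\to M$ to its pair of endpoints. Concatenation gives $K_t\circ K_{t'}\cong K_{t+t'}$, and reversibility makes $K_t$ symmetric. For small $t$ the non-empty fibers are contractible, by straightening, so $K_t$ is the constant sheaf on $\{\dist\leq t\}$. Thus $K_t$ is the quantization of the geodesic flow constructed by Guillermou, Kashiwara, and Schapira~\cite[Section~3]{GKS}. (Their Riemannian example applies unchanged: for small $t>0$ the hypersurface $\{\dist=t\}$ is smooth and its inward conormal is the graph of $\phi_t$.)

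Identify a unit vector with the ray opposite to its Legendre transform, and write $SS$ for the singular support minus the zero section. We use the following facts.
\begin{enumerate}
\item The functor $G\mapsto K_t\circ G$ is an autoequivalence of the bounded derived category of sheaves on $M$, and $SS(K_t\circ G)=\phi_t(SS(G))$.
\item The complex $K_t$ is locally constant near any pair of points that are not joined by a geodesic of length $t$.
\item (Microlocal Morse lemma, \cite[Section~5.4]{KS}.) If $h$ is smooth near $\{a\leq h<a'\}$ and $dh\notin SS(G)$ on that set, then $H^*(\{h<a'\};G)\cong H^*(\{h\leq a\};G)$.
\end{enumerate}

Fix $s>0$ with $4s$ less than the injectivity radius. Fix $0<\varepsilon<s/10$ so small that, whenever $\dist(p,q)=s/4$, the closed balls $B(p,\varepsilon)$ and $B(q,\varepsilon)$ are strictly separated by a hyperplane in normal coordinates at $p$. We call $L\geq s$ a {\it return time} if $\delta(L)\leq\varepsilon$.

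Fix a return time $L$ and points $p,q$ with $\dist(p,q)=s/4$, and set $B=B(p,s)$. Let $\cP$ be the space of continuous paths $[0,L]\to M$ starting at $p$, and $P\subset\cP$ the $1$-Lipschitz ones. Both are contractible. A subscript $A$ restricts the endpoint to $A\subset M$.

\begin{lemma}\label{rank-one}
The space $Q=H^*(P_B,P_q)$ is one-dimensional.
\end{lemma}

\begin{proof}
Let $Z$ be the constant sheaf on $B\setminus\{q\}$, extended by zero. Set $G=K_L\circ Z$ and $N'=K_L^{-1}\circ\F_p$. By the symmetry of $K_L$,
\begin{equation}\label{pairing}
H^*(M;N'\otimes G)\cong H^*(M;\F_p\otimes Z)=\F,
\qquad
H^*(G_z)\cong H^*(B,q;K_L\circ\F_z).
\end{equation}
In particular $H^*(G_p)=Q$.

Let $h=\dist(p,\cdot)$. The complex $K_L\circ\F_z$ is locally constant outside $B(z,\varepsilon)$, so $G$ vanishes where $h>s+\varepsilon$. Likewise, $N'$ is locally constant outside $B(p,\varepsilon)$. Moreover,
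$$
SS(G)\subset\phi_L(S_qM)\cup\phi_{L+s}(S_pM).
$$
The first set lies over $B(q,\varepsilon)$ and the second over $\{|h-s|\leq\varepsilon\}$. No vector of the second set points straight at $p$, for its geodesic would have been farther than $s$ from $p$ at time $L$. Hence $dh\notin SS(G)$ where $s/2\leq h<2s$, and the same holds for $N'\otimes G$. By the Morse lemma, both complexes have the same cohomology on $M$ as on $B(p,s/2)$.

Cut this ball by the separating hyperplane into compact convex pieces $C_p\ni p$ and $C_q\ni q$. Then $G$ is constant on $C_p$, and $N'$ is constant on $C_q$. By Mayer-Vietoris, and because $K_L\circ\F_M=\F_M$,
$$
H^*(C_q;G)\cong H^*(M;G)\cong H^*(M;Z)=0 .
$$
Therefore $H^*(C_q;N'\otimes G)=0$, and
$$
H^*(M;N'\otimes G)\cong H^*(C_p,C_p\cap C_q;N')\otimes Q .
$$
By~\eqref{pairing} this tensor product is one-dimensional, and hence so is $Q$.
\end{proof}

\subsection{An approximate Bott-Samelson theorem}
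For periodic flows the next result comes from counting conjugate points (cf.~\cite[Chapter~7]{Besse}). Lemma~\ref{rank-one} takes the place of that count.

\begin{proposition}\label{skeleton}
The Betti numbers of $\Omega_p$ are bounded. If $L$ is a return time and $t=L+s$, there is an integer $r$, independent of $p$, such that $H^i(\Omega_p)\to H^i(\Omega_p^t)$ is bijective for $i\leq r$, and $H^i(\Omega_p^t)=0$ for $i>r$.
\end{proposition}

\begin{proof}
Suppose a complex $E$ is bounded below and locally constant on the simply connected set $M\setminus B(p,\varepsilon)$. There is then a spectral sequence
\begin{equation}\label{ss}
\widetilde H^i(M)\otimes H^j(E_q)\Longrightarrow H^{i+j}(M,B;E),
\end{equation}
whose non-zero columns satisfy $2\leq i\leq n$. We apply it three times.

First take $N=K_L\circ\F_p$, and let $\lambda$ be the top degree of $H^*(P_q)$. By~\eqref{ss} the top degree of $H^*(P,P_B)$ is $\lambda+n$, so that of $H^*(P_B)$ is $r:=\lambda+n-1>\lambda$. Consequently $Q$ lies in degree $r$ and maps isomorphically onto $H^r(P_B)$.

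Next let $\cF$ be the derived direct image of the constant sheaf under the fibration $\cP\to M$, and let $W$ be the fiber of $\cF\to N$. Since $H^*(M;W)=0$, we have $H^i(\cP_B,P_B)\cong H^{i+1}(M,B;W)$. The triple $(\cP_B,P_B,P_q)$ gives an exact sequence
$$
H^i(\cP_B,P_B)\to H^i(W_q)\to Q^i\to H^{i+1}(\cP_B,P_B).
$$
If $W_q$ were acyclic, \eqref{ss} would give $Q=0$. Let $l$ be the lowest degree of $H^*(W_q)$. By~\eqref{ss}, $H^i(\cP_B,P_B)=0$ for $i\leq l$. Hence $l=r$ and $H^r(W_q)\cong Q$. It follows that $H^i(\cP_B)\to H^i(P_B)$ is bijective for $i\leq r$.

Parametrize the loops in $\Omega_p^t$ by $[0,t]$ and restrict them to $[0,L]$. This maps $\Omega_p^t$ onto $P_B$ with contractible fibers, and extends to a homotopy equivalence $\Omega_p\to\cP_B$. The Vietoris-Begle theorem gives the second assertion. There are no geodesic loops of length $t$, so $K_t$ is locally constant near the diagonal and $r$ does not depend on $p$.

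Finally, choose $z\in H_r(\Omega_p)$ that pairs non-trivially with the image of $H^r(W_q)$. Concatenation $\Omega_p\times\cP\to\cP$ and evaluation on $z$ define a morphism $\cF\to\cF[-r]$. Let $E$ be the fiber of $W\to\cF\to\cF[-r]$. Both $H^*(M;E)$ and $H^*(B,q;E)$ are one-dimensional and lie in degree $r+1$. Since $H^r(W_q)\to H^0(\cF_q)$ is bijective, $H^*(E_q)$ vanishes in degrees at most $r$, and the map $H^*(M;E)\to H^*(E_q)$ is zero. Thus
$$
H^*(M,q;E)\cong H^*(M;E)\oplus H^{*-1}(E_q).
$$
Suppose $H^*(E_q)$ is non-zero, with lowest degree $l'$. Then $H^{\leq l'+1}(M,q;E)$ has dimension at least two. But $H^{\leq l'+1}(M,B;E)=0$ by~\eqref{ss}, so this space injects into $H^*(B,q;E)$, a contradiction. Hence $H^i(\cP_q,P_q)\cong H^{i-r}(\cP_q)$ for all $i$, and the Betti numbers of $\Omega_p$ are eventually periodic.
\end{proof}

By a theorem of McCleary~\cite{McCleary} (see also~\cite{Saneblidze}), if the cohomology algebra of a simply connected finite complex needs two or more generators, then its loop space has unbounded Betti numbers. Therefore
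$$
H^*(M)=\F[x]/(x^{m+1}),\qquad \deg x=d\geq2,\qquad n=dm .
$$
Set $\nu=n+d-2$ and $i_j=(j-1)\nu+d-1$. The Eilenberg-Moore spectral sequence collapses for reasons of degree. It shows that $\widetilde H^*(\Omega_p)$ is one-dimensional in the degrees
\begin{equation}\label{degrees}
i_1<\nu<i_2<2\nu<\cdots,\qquad\text{where } j\nu-i_j=n-1,
\end{equation}
and vanishes in all others.

\section{Symmetric classes on the loop space}\label{classes}

The group $V=\{1,\rho,\iota,\sigma\}$ acts on the circle, and hence on $\Lambda$, by
$$
\rho(\tau)=-\tau,\qquad \iota(\tau)=\tau+\tfrac12,\qquad \sigma(\tau)=\tfrac12-\tau .
$$
We write $H_V^*$ and $H_\rho^*$ for Borel cohomology. We have $H^*(BV)=\F[w,b]$, where the characters $w$ and $b$ have kernels $\langle\iota\rangle$ and $\langle\rho\rangle$. Let $\rho$ act trivially on $M^2$, and let $\iota$ exchange the factors. Then $\gamma\mapsto(\gamma(0),\gamma(\frac12))$ is equivariant, and the equivariant cohomology of $M^2$ acts on that of $\Lambda$. Denote by $x_0,x_1$ the pullbacks of $x$ from the two factors, and set
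$$
R=H_\rho^*(M)=\F[w,x_0]/(x_0^{m+1}).
$$

We use the localization theorem~\cite[Chapter~III]{tomDieck} in the following form. For a compact pair, inverting $w$ in $H_\rho^*$ allows us to restrict to the fixed set of $\rho$. Inverting $b$ in $H_V^*$ allows us to restrict to the union of the fixed sets of $\iota$ and $\sigma$. For example,
\begin{equation}\label{diagonal}
H_V^*(M^2)[b^{-1}]\cong H_V^*(M)[b^{-1}]=R[b^{\pm1}].
\end{equation}

Two classes are basic. The first is the Thom class $U\in H_V^n(M^2,M^2\setminus\diag)$, which freely generates $H_V^*(M^2,M^2\setminus\diag)$ over $R[b]$. For the second, pull $x$ back by the evaluation map $\Lambda\times S^1\to M$ and integrate over the circle. The result vanishes on $M$. Since $H_V^{d-2}(M)=H^{d-2}(BV)$, it lifts uniquely to a class $\alpha\in H_V^{d-1}(\Lambda,M)$.

\begin{lemma}\label{torsion}
For some $k$ we have $b^k(b+w)\alpha=0$.
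\end{lemma}

\begin{proof}
The Euler class of the circle bundle is $b(b+w)$. By the Gysin sequence, $b(b+w)\alpha$ vanishes in $H_V^*(\Lambda)$, so it is the coboundary of a class in $H_V^*(M)$. By~\eqref{diagonal}, a power of $b$ times that class extends to $M^2$, and hence to $\Lambda$.
\end{proof}

\subsection{Cutting a loop along parallel chords}
Let $Y_j$ be the pair $(\Lambda,M)$ if $j$ is odd, and the pair $(M^2,M^2\setminus\diag)$ if $j$ is even.

\begin{proposition}\label{Theta}
For each $j\geq1$ and each subgroup $G\subset V$ there is an $H_G^*(M^2)$-linear map $\Theta_j:H_G^*(Y_j)\to H_G^*(\Lambda,M)$, compatible with restriction to subgroups, such that the class
$$
\theta_j=\Theta_j(\alpha)\quad(j\text{ odd}),\qquad \theta_j=\Theta_j(U)\quad(j\text{ even})
$$
has degree $i_j$ and restricts to the generator of $H^{i_j}(\Omega_p)$. Moreover, $\theta_1=\alpha$.
\end{proposition}

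\begin{proof}
{\it Construction.} Embed $M$ in a Euclidean space, let $\pr$ be the retraction of a tubular neighborhood, and take $\eta>0$ small. Consider the $(j-1)$-simplex
$$
\Delta=\{-\tfrac14=\tau_0\leq\tau_1\leq\cdots\leq\tau_j=\tfrac14\},
$$
on which $\sigma$ acts trivially and $\rho$ acts by $(\tau_i)\mapsto(-\tau_{j-i})$. On $\Lambda\times\Delta$ put $y_i=\gamma(\tau_i)$ and $z_i=\gamma(\frac12-\tau_i)$. Note that $y_0=z_0$ and $y_j=z_j$. Let $\mathcal C$ be the closed set where $y_i=z_i$ for all $i$, and $\mathcal U$ the open set where $|y_i-z_i|<\eta$ for all $i$.

On $\mathcal U$ we cut $\gamma$ into loops $\gamma_1,\ldots,\gamma_j$. For $0\leq\lambda\leq1$ set
$$
\tau=(1-\lambda)\tau_{i-1}+\lambda\tau_i,\qquad
2v=(1-\lambda)(z_{i-1}-y_{i-1})+\lambda(z_i-y_i),
$$
$$
\gamma_i(-\tfrac14+\tfrac\lambda2)=\pr(\gamma(\tau)+v),\qquad
\gamma_i(\tfrac34-\tfrac\lambda2)=\pr(\gamma(\tfrac12-\tau)-v).
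$$
The loop $\gamma_i$ is constant if $\tau_{i-1}=\tau_i$ or if $\gamma$ is constant. The map
$$
\Gamma=\big(\gamma_1,(y_1,z_1),\gamma_2,\ldots,(y_{j-1},z_{j-1}),\gamma_j\big)
$$
takes values in the product of pairs $Y_1\times\cdots\times Y_{2j-1}$. It is equivariant if $\sigma$ acts on each factor, while $\rho$ acts on each factor and reverses their order.

Let $T$ be the product of the first $j-1$ factors, and identify the last $j-1$ factors with $T$ by means of $\rho$. The target becomes $T\times T\times Y_j$. On $T\times T$ the element $\sigma$ acts diagonally and $\rho$ exchanges the factors. Let $\beta\in H_\sigma^*(T)$ be the product of the classes $\alpha$ and $U$ on the factors of $T$. Steenrod's external square of $\beta$ pulls back to a class $\hat\beta\in H_V^*(T\times T)$, whose underlying ordinary class is $\beta\times\beta$.

For $\xi\in H_G^*(Y_j)$, the class $\Gamma^*(\hat\beta\times\xi)$ is supported on $\mathcal C$. By excision it defines an element of $H_G^*\big((\Lambda,M)\times(\Delta,\partial\Delta)\big)$, and we let $\Theta_j(\xi)$ be its integral over $\Delta$. The degree of $\theta_j$ is $j(d-1)+(j-1)(n-1)=i_j$.

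The map $\mathcal U\to M^2$ that comes from the central factor has the form $(\pr(\gamma(\tau)+v),\pr(\gamma(\frac12-\tau)-v))$, with $v=0$ for even $j$. Scaling $(\tau,v)$ to zero is an equivariant homotopy from it to $(\gamma(0),\gamma(\frac12))$. This proves linearity.

\medskip
\noindent{\it Restriction to $\Omega_p$.} Forget the group action. The construction makes sense if the times $(\tau,\frac12-\tau)$ at which $\gamma$ is evaluated are deformed linearly to $(2\tau+\frac12,1)$, and this does not change $\theta_j$. On $\Omega_p$ we now have $z_i=p$.

Let $D$ be a small open ball about $p$, much larger than $\eta$, and let $O=M\setminus\{p\}$. Regard $x$ as a class in $H^d(M,D)$, and let $u$ generate $H^n(M,O)$. The factor $U(y_i,z_i)$ becomes $u(y_i)$. One half of $\gamma_i$ lies in $D$. Scaling $v$ to zero deforms the other half to an arc of $\gamma$ while keeping its endpoints in $D$. So $\alpha(\gamma_i)$ is the integral of $x$ over that arc. Consequently $\theta_j|_{\Omega_p}$ is the restriction of $c_{2j-1}$, where $c_k$ is the iterated integral (cf.~\cite{Chen})
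$$
c_k=\int_{0\leq t_1\leq\cdots\leq t_k\leq1}a_1(\gamma(t_1))\cdots a_k(\gamma(t_k))\ \in\ H^*(\cP_{A_k}).
$$
Here $\cP$ consists of the paths $[0,1]\to M$ starting at $p$, and $(a_k,A_k)$ is $(x,D)$ for odd $k$ and $(u,O)$ for even $k$.

Because $p\in D$ and $D\cup O=M$, the integrand is a class relative to every face of the simplex except $t_k=1$. It is relative to that face too when $\gamma(1)\in A_k$. With $c_0=1$, Stokes' formula gives the coboundary
$$
\partial c_k=c_{k-1}\,a_k(\gamma(1))\quad\text{in}\quad
H^*(\cP,\cP_{A_k})\cong H^*(\cP_{A_{k-1}},\cP_{D\cap O}).
$$

We show by induction that $c_k$ is non-zero on the fiber. In the Serre spectral sequence over $(A_{k-1},D\cap O)$, the class $\partial c_k$ has leading term $a_k\otimes c_{k-1}|_{\rm fiber}$. This term lies in the first non-zero column, so it is not a boundary, and $c_k\neq0$. For odd $k$ we are done, as $D$ is contractible. For $k=2j$ the degree of $c_k$ is $j\nu$. Restriction to the fiber is injective in this degree, since $H^i(O)=0$ for $i>n-2$, while $H^{j\nu-i}(\Omega_p)=0$ for $0<i\leq n-2$.
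\end{proof}

\section{Volumes of sets of loops}\label{volumes}

Write $H(t)=H_\rho^*(\Lambda^t,M)$ and $H(\infty)=H_\rho^*(\Lambda,M)$. These are graded $R$-modules. By the Leray-Hirsch theorem, $R$ maps onto the cohomology of the projectivized tangent bundle $SM/\!\pm$, which has dimension
$$
\mu=n(m+1).
$$

\begin{definition}
The {\it volume} of $\Lambda^t$ is $\vol(t)=\dim H(t)/\mu$.
\end{definition}

The fixed sets of $\rho$, $\sigma$, and $V$ in $\Lambda^t$ are spaces of Lipschitz paths with free endpoints. Each of them deformation retracts onto $M$. In particular $H(t)[w^{-1}]=0$.

\subsection{Integrality of the volume}

\begin{lemma}\label{integrality}
Let $L$ be a return time and $t=L+s$. For some $k$ we have
$$
H(t)=R\theta_1\oplus\cdots\oplus R\theta_k,
$$
and each summand is isomorphic to $R/(e_j)$, where $e_j$ has degree $n$ and $e_j\equiv w^n$ modulo $x_0$. In particular, $\vol(t)=k$.
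\end{lemma}

\begin{proof}
The fixed set of $\rho$ in $\Omega_p^t$ is contractible. Hence $H_\rho^*(\Omega_p^t,p)$ is a finitely generated torsion $\F[w]$-module, and the Gysin sequence shows that $\widetilde H^*(\Omega_p^t)$ has even dimension. By Proposition~\ref{skeleton} and~\eqref{degrees}, it occupies the degrees $i_1,\nu,\ldots,i_k,k\nu$ for some $k$.

Consider the Leray spectral sequence for $H(t)$ over $M\times B\langle\rho\rangle$. By Proposition~\ref{skeleton} its coefficient sheaves agree with those of $(\Lambda,M)$ in these degrees, so they are constant. Thus it has $2k$ rows, each free of rank one over $R$. Row $i_j$ is generated by the permanent cycle $\theta_j$. The first possible differential is $d_n$, which sends the generator of row $j\nu$ to $e_j\theta_j$ for some $e_j\in R$ of degree $n$.

Invert $w$, and suppose $j$ is the largest index for which $e_j$ is not a unit. All rows above $j\nu$ vanish after $d_n$, so a non-zero quotient of row $i_j$ survives. This contradicts $H(t)[w^{-1}]=0$. Hence $e_j\equiv w^n$ modulo $x_0$ for all $j$.

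The $e_j$ are therefore not zero divisors, and the limit of the spectral sequence is $\bigoplus_j(R/e_j)\theta_j$. Its $j$-th summand has dimension $\mu$ and top degree $i_j+2n-1$. In $H(t)$ the class $e_j\theta_j$ can come only from lower rows. Its degree $i_j+n$ exceeds $i_{j-1}+2n-1$, so it is zero.
\end{proof}

\begin{corollary}\label{generators}
The classes $\theta_j$ generate $H(\infty)$ over $R$, and $\dim R\theta_j\leq\mu$. If $j$ is odd, then $x_1\theta_j\in R\theta_j$.
\end{corollary}

\begin{proof}
Every homology class of $\Omega_p$ is carried by some $\Omega_p^t$, so the integer $r$ of Proposition~\ref{skeleton} tends to infinity with $L$. The map $H(\infty)\to H(L+s)$ is bijective in degrees less than $r$. The first assertion now follows from Lemma~\ref{integrality}.

Since $\deg x_1\alpha=2d-1\leq i_2$, we can write $x_1\alpha=\zeta\alpha+\kappa\theta_2$, with $\zeta\in R$ of degree $d$ and $\kappa\in\F$. Restriction to $\Omega_p$ kills $w$, $x_0$, and $x_1$, so $\kappa=0$. Now apply $\Theta_j$.
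\end{proof}

It follows that whenever $H(\infty)\to H(t)$ is onto, $\vol(t)$ is at most the minimal number of generators of $H(t)$. We are interested in the case of equality.

\begin{definition}
A number $t>0$ is {\it saturated} if $H(\infty)\to H(t)$ is onto, $\vol(t)$ is an integer $g$, and $H(t)$ is generated over $R$ by $g$ elements.
\end{definition}

By Nakayama's lemma the generators can then be chosen among the $\theta_j$. Counting dimensions gives a finite set $J$, possibly empty, such that
\begin{equation}\label{free}
H(t)=\bigoplus_{j\in J}R\theta_j,\qquad \dim R\theta_j=\mu\ \text{ in }H(t).
\end{equation}
By Lemma~\ref{integrality}, $L+s$ is saturated for every return time $L$.

\subsection{Symmetrization}

\begin{proposition}\label{halving}
If $t$ is saturated, then so is $t/2$.
\end{proposition}

\begin{proof}
Let $\cH=H_V^*(\Lambda^t,M)$. The Gysin sequence for $\langle\rho\rangle\subset V$ gives
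$$
0\to\cH/b\cH\to H(t)\to\ker(b:\cH\to\cH)\to0 .
$$
So the graded $\F[b]$-module $\cH$ is finitely generated. Say it has $f$ free summands and $f'$ cyclic torsion summands. Let $Z\subset H(t)$ be the image of $\cH$, and $Z_0$ the image of its torsion. Then
\begin{equation}\label{count}
\dim Z=f+f',\qquad \dim Z_0=f',\qquad \dim H(t)=\dim Z+\dim Z_0 .
\end{equation}

The fixed set of $\iota$ in $\Lambda^t$ consists of the loops that are traversed twice, and is a copy of $\Lambda^{t/2}$. The fixed set of $\sigma$ contributes nothing to the localization, because it has the same cohomology as the fixed set of $V$. Therefore
\begin{equation}\label{local}
\cH[b^{-1}]\cong H(t/2)[b^{\pm1}],\qquad\text{and}\qquad f=\dim H(t/2).
\end{equation}

Split the set $J$ of~\eqref{free} into its odd and even elements, $J_o$ and $J_e$.

Let $j\in J_o$. Multiplication by $b+w$ is injective on~\eqref{local}, so Lemma~\ref{torsion} and the linearity of $\Theta_j$ show that $\theta_j$ is a torsion element of $\cH$. Hence $Z_0$ contains $S\theta_j$, where $S$ is the image of $H_V^*(M^2)$ in $H_\rho^*(M^2)$. The ring $S$ contains $w$, the transfer $x_0+x_1$, and the external square $x_0x_1$. Consequently $H_\rho^*(M^2)=S+x_0S$. By Corollary~\ref{generators} we have $R\theta_j=S\theta_j+x_0S\theta_j$, which gives the symmetrization inequality
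\begin{equation}\label{symmetrization}
\dim S\theta_j\geq\mu/2 .
\end{equation}

Let $j\in J_e$. The restriction $H_V^*(Y_j)\to H_\rho^*(Y_j)=RU$ is onto, so $Z$ contains all of $R\theta_j$.

Thus $Z_0$ contains $Z_0'=\bigoplus_{J_o}S\theta_j$, and $Z$ contains $Z'=Z_0'\oplus\bigoplus_{J_e}R\theta_j$. By~\eqref{count} and~\eqref{symmetrization},
$$
|J|\,\mu=\dim Z+\dim Z_0\ \geq\ |J_e|\,\mu+2\dim Z_0'\ \geq\ |J|\,\mu .
$$
Equality holds throughout. Hence $Z=Z'$, $Z_0=Z_0'$, and $f=|J_e|\,\mu$. In other words, $\vol(t/2)=|J_e|$.

Since $Z=Z'$, Nakayama's lemma shows that $\cH$ is the sum of its torsion and the images of the maps $\Theta_j$, $j\in J_e$. After inverting $b$, each of these images is a cyclic $R[b^{\pm1}]$-module, by~\eqref{diagonal}. So the classes $\theta_j$, $j\in J_e$, generate~\eqref{local} over $R[b^{\pm1}]$. It follows that $H(t/2)/(w,x_0)$ has dimension at most $|J_e|$, and $H(t/2)$ is generated by $|J_e|$ elements.

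Finally, these classes $\theta_j$ are defined on the whole fixed set of $\iota$ in $\Lambda$, so they come from $H(\infty)[b]$. Hence $H(\infty)\to H(t/2)$ is onto.
\end{proof}

\begin{corollary}\label{dense}
Saturated numbers are dense in $(0,\infty)$.
\end{corollary}

\begin{proof}
Fix $a>0$ and an integer $k\geq1$. Choose $L>\max(a,s)$ with $\delta(L)\leq\varepsilon/(3k)$. The function $\delta$ is subadditive, so $jL+s$ is saturated for $k\leq j\leq3k$. Consecutive terms of this progression have ratio at most $1+1/k$, and its last term is at least twice its first. Some number $2^ia$, with $i\geq0$, therefore lies within a factor $1+1/k$ of one of the terms. Apply Proposition~\ref{halving} to that term $i$ times.
\end{proof}

\section{Recurrent geodesic flows}\label{proofs}

\begin{maintheorem}{II}
If a reversible Finsler metric on a closed manifold is almost refocusing, then its geodesic flow is periodic. More precisely, the universal cover is compact and Zoll.
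\end{maintheorem}

\begin{proof}
{\it Reduction to the simply connected case.} Take $L$ large with $\delta(L)$ small. For each unit-speed geodesic $\gamma$ of the universal cover there is a unique deck transformation $g$ with $\dist(\gamma(L),g\gamma(0))\leq\delta(L)$. It does not depend on $\gamma$, because the unit tangent bundle is connected. Reversing $\gamma$ gives $\dist(\gamma(0),g\gamma(L))\leq\delta(L)$, and hence $\dist(\gamma(0),\gamma(2L))\leq2\delta(L)$. So the cover has diameter at most $2L$ and is almost refocusing. We may assume that $M$ is simply connected.

\medskip
\noindent{\it The flow is periodic.} Let $c$ be the supremum of the numbers $t$ for which $H(\infty)\to H(t)$ is zero. It is positive because short loops contract equivariantly to their base points. It is finite because $\alpha$ is non-zero on $\Omega_p^t$ for large $t$.

We use the usual manifold of closed broken geodesics with a large even number of equally spaced vertices. The energy $E$ is a $\rho$-invariant $C^1$ function on it, smooth near its non-constant critical points, which are the closed geodesics. For $t\leq c+1$ let $X^t=\{E\leq t^2\}$. Sampling at the vertices defines a map $\Lambda^t\to X^t$, and parametrizing with constant speed defines a map $X^t\to\Lambda^t$. Both maps commute with $\rho$ and fix base points. Up to equivariant homotopy relative to $M$, they are compatible with the inclusions into $\Lambda$, and the composite $X^t\to\Lambda^t\to X^t$ is the identity. Hence a class in $H(\infty)$ vanishes on $X^t$ if and only if it vanishes on $\Lambda^t$.

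Let $C\subset SM$ be the fixed set of $\phi_c$. It is the critical set of $E$ at level $c^2$, and $\rho$ acts on it by $v\mapsto-v$. Let $I$ be the kernel of $R\to H_\rho^*(C)$. Suppose that $C\neq SM$. The top class of the connected manifold $SM/\!\pm$ then vanishes on $C/\!\pm$, so $\dim R/I<\mu$.

The ideal $I$ is finitely generated, so it vanishes on an invariant neighborhood $\mathcal N$ of $C$ in the manifold of broken geodesics. For small $\eta>0$, an equivariant pseudo-gradient flow deforms $X^{c+\eta}$ into $X^{c-\eta}\cup\mathcal N$, keeping $M$ fixed. Every $\theta_j$ vanishes on $(X^{c-\eta},M)$. The cup-product argument of Lusternik and Schnirelmann gives $I\theta_j=0$ in $H(c+\eta)$ for all $j$.

By Corollary~\ref{dense} there is a saturated $t\in(c,c+\eta)$, and $H(t)\neq0$ by the definition of $c$. But every $R\theta_j\subset H(t)$ has dimension less than $\mu$, which contradicts~\eqref{free}. Thus $\phi_c$ is the identity.

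\medskip
\noindent{\it The metric is Zoll.} Now that the flow is a circle action, the lengths of closed geodesics form a discrete set, and the non-constant critical points of $E$ form non-degenerate critical manifolds (cf.~\cite{RW}). Let $\ell\leq c$ be the least of these lengths. For $t$ slightly larger than $\ell$, the Thom isomorphism for the negative bundle gives $H_\rho^*(X^t,M)\neq0$, and so $H(t)\neq0$. Choosing $t$ saturated shows that $c\leq t$. Hence $\ell=c$, and every geodesic has prime length $c$.
\end{proof}

\begin{maintheorem}{I}
The geodesic flow of a Riemannian or reversible Finsler metric on a closed manifold is equicontinuous if and only if it is periodic.
\end{maintheorem}

\begin{proof}
A periodic flow is equicontinuous by compactness. Conversely, if the flow is equicontinuous, the Arzel\`a-Ascoli theorem gives a uniformly convergent sequence $\phi_{t_i}$ with $L_i=t_{i+1}-t_i\to\infty$. Then $\phi_{L_i}$ tends uniformly to the identity, and Theorem~\ref{refocusing} applies.
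\end{proof}

\begin{proof}[Proof of Theorem~\ref{Jacobi}]
Let $F^S(v)=(F(v)+F(-v))/2$, and let $\omega$ be its Hilbert $1$-form on the manifold of tangent directions. By the superposition principle~\cite[Section~3]{AP}, the metrics $F$ and $F^S$ have the same unparametrized geodesics. So the orbits of the flow $\phi_t$ of $F$ are tangent to the kernel of $d\omega$.

The flow is equicontinuous, and as above we find $L_i\to\infty$ with $\phi_{L_i}$ tending uniformly to the identity. Let $\ell_i(v)$ be the integral of $\omega$ along the orbit from $v$ to $\phi_{L_i}(v)$. This is the $F^S$-length of the corresponding geodesic segment. For a smooth path $\zeta$ from $v$ to $v'$, Stokes' formula gives
$$
\ell_i(v')-\ell_i(v)=\int_{\phi_{L_i}\circ\zeta}\omega-\int_\zeta\omega .
$$
We may take $\zeta$ of bounded length. The curves $\phi_{L_i}\circ\zeta$ then have bounded length and converge uniformly to $\zeta$, so the right-hand side tends to zero uniformly in $v$ and $v'$. Thus $\ell_i\to\infty$ while its oscillation tends to zero, and $F^S$ is almost refocusing.

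By Theorem~\ref{refocusing}, the universal cover is compact and the lift of $F^S$ is Zoll. Its prime geodesics form a connected smooth family of closed extremals of $F$, so they all have the same $F$-length, and the lift of $F$ is Zoll too. By~\cite[Theorem~II]{AP}, a geodesically reversible Zoll metric is the sum of a reversible metric and the differential of a function. Averaging this function over the finite group of deck transformations shows that $F-F^S$ is exact on $M$.
\end{proof}

\end{document}
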